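\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\epf}{\hfill$\Box$\medskip}

\title{How sharp is the vertex Ramsey threshold of a random graph?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is vertex Ramsey for $(H_1,\dots,H_r)$ if every $r$-coloring of its vertices produces, for some $i$, a copy of $H_i$ in color $i$. In 2000, Friedgut and Krivelevich proved that this property has a sharp threshold in $G(n,p)$ when all the $H_i$ are the same strictly $1$-balanced graph, and they suggested that the balance condition is unnecessary. We confirm this and decide the question for every tuple of graphs. The threshold is sharp, with a window of relative width $O((\log n)^{-1/3})$, unless $r=2$ and both graphs are matchings, in which case it is coarse. The proof adapts the trees of random edges that Sudakov and Vondr\'ak used for randomly perturbed hypergraphs.
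\end{abstract}

\section{Introduction}

Questions about coloring the random graph $G(n,p)$ go back to Erd\H{o}s and R\'enyi \cite{ER}. A proper coloring forbids an edge inside each color class, and one obtains a large family of related problems by forbidding other graphs. Fix $r\ge2$ and graphs $H_1,\dots,H_r$, each with at least one edge. A coloring of the vertices of a graph $G$ with colors $1,\dots,r$ is {\em good} if, for every $i$, the vertices of color $i$ span no copy of $H_i$. Copies need not be induced. We call $G$ {\em Ramsey} if it has no good coloring. For instance, when the $H_i$ are stars, good colorings are defective colorings, in which each class has a prescribed bound on its maximum degree.

The order of the threshold for this property is known. Let $m_1(H)$ be the maximum of $e(J)/(v(J)-1)$ over subgraphs $J\subseteq H$ with at least two vertices. Number the graphs so that $m_1(H_1)\ge\dots\ge m_1(H_r)$, and put
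$$ a=m_1(H_2),\qquad m=\max\Big\{\frac{e(J)+a}{v(J)}:\ J\subseteq H_1,\ v(J)\ge2\Big\}. $$
Then $m\ge a\ge1$. We have $m=a$ exactly when $m_1(H_1)=m_1(H_2)$, and $m=1$ exactly when all the $H_i$ are forests. Call the tuple {\em exceptional} if $r=2$ and both graphs are matchings, that is, have maximum degree one. By results of {\L}uczak, Ruci\'nski and Voigt \cite{LRV} and of Kreuter \cite{Kr}, every other tuple has constants $c_0,c_1>0$ such that
\begin{equation}\label{order}
\lim_{n\to\infty}\Pr[G(n,p)\mbox{ is Ramsey}]=
\begin{cases}0&\mbox{if }p\le c_0n^{-1/m},\\ 1&\mbox{if }p\ge c_1n^{-1/m}.\end{cases}
\end{equation}

The threshold is {\em sharp} if this change takes place while $p$ grows by a factor $1+o(1)$. Using Friedgut's criterion \cite{F99}, Achlioptas and Friedgut \cite{AF} proved sharpness for proper colorings with $r\ge3$ colors. Friedgut and Krivelevich \cite{FK} proved it for non-exceptional tuples $(H,\dots,H)$ with $H$ {\em strictly $1$-balanced}, meaning that only $H$ itself attains the maximum in $m_1(H)$. They expected the assumption to be unnecessary. Recently Hancock, Hyde and Kupperschmitt \cite{HHK} obtained sharp thresholds for asymmetric tuples, again under balance conditions. Such conditions also appear in the work of Friedgut, Kuperwasser, Samotij and Schacht \cite{FKSS} on edge colorings. Among the graphs that are not strictly $1$-balanced are all trees with two or more edges, all disconnected graphs, and a triangle with a pendant edge.

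Our main result removes all balance conditions, and it also bounds the width of the transition.

\begin{theorem}\label{main}
Let $r\ge2$ and let $(H_1,\dots,H_r)$ be a non-exceptional tuple of graphs, each with at least one edge. Define $\hat p=\hat p(n)$ by $\Pr[G(n,\hat p)\mbox{ is Ramsey}]=1/2$. If $0<\epsilon<1$ and $\epsilon=\omega\big((\log n)^{-1/3}\big)$, then $G(n,(1+\epsilon)\hat p)$ is almost surely Ramsey and $G(n,(1-\epsilon)\hat p)$ is almost surely not Ramsey.
\end{theorem}

The exceptional tuples have to be excluded. This is a simple observation, classical for $H_1=H_2=K_2$, which we record to complete the classification.

\begin{theorem}\label{coarse}
For an exceptional tuple and any fixed $0<c<1$, the probability that $G(n,c/n)$ is Ramsey stays bounded away from $0$ and $1$ as $n\to\infty$.
\end{theorem}

We begin as is usual for such problems (see \cite{F05}). If the window is wide, then Bourgain's theorem gives a small sparse graph $B$ whose addition to $G(n,p)$ at a random place is more likely to make it Ramsey than the addition of many random edges. To rule this out, we view the successful placements of $B$ as a dense hypergraph and use an idea of Sudakov and Vondr\'ak \cite[Lemma 4.5]{SV}. Continuing work of Krivelevich, Sudakov and Tetali \cite{KST}, they studied how random edges destroy the $2$-colorability of a dense hypergraph. They grow a tree whose branches have many extensions to edges of the hypergraph, and in which the children of each node form a random edge. Since no random edge is monochromatic, one can descend the tree with a choice of colors at every step. For us, random copies of the $H_i$ play the part of the random edges.

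For unbalanced graphs it is not enough to find a placement of $B$ that is well colored, because its edges may form forbidden copies together with the rest of the graph. We therefore grow a tree with very many branches. Among them we find a placement of $B$ all of whose monochromatic edges are {\em already present} among the added random edges. Such a placement creates no monochromatic copy of anything, so the structure of the $H_i$ plays no further role.

We dispose of the exceptional tuples in Section 2. Section 3 constructs the tree and applies it to forests, where one branch suffices. All remaining tuples are treated in Section 4.

\begin{remark}
We do not prove that $\hat p\,n^{1/m}$ converges, and we do not expect the bound $(\log n)^{-1/3}$ to be optimal. Convergence of the threshold was recently established for some models with independent constraints, by Carenini \cite{Ca} for random $k$-SAT and by Zakharov \cite{Za} for hypergraph $2$-coloring.
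\end{remark}

\paragraph{Notation.} We write $G+G'$ for the union of two graphs and $G\sqcup G'$ for their disjoint union. The number of edges spanned by a vertex set $S$ is $e(S)$. A {\em placement} of a graph $B$ in a set $Y$ is an injection $\beta:V(B)\to Y$, and $\beta(B)$ is the resulting copy of $B$. Once $V(B)$ is ordered, we regard placements as sequences. A {\em pseudoforest} is a graph with at most one cycle in each component, or equivalently one with $e(S)\le|S|$ for all $S$.

An event holds {\em almost surely} (a.s.) if its probability tends to $1$ as $n\to\infty$. Implicit constants may depend on the tuple, logarithms are natural, and we ignore rounding where it is immaterial.

\section{Two matchings}

We recall some standard facts about $G(n,c/n)$ for fixed $0<c<1$ (see \cite{ER,JLR}). This graph is a.s.\ a pseudoforest, and it a.s.\ contains any fixed forest. It is acyclic with probability bounded away from zero. The numbers of its cycles of lengths $\ell=3,4,\dots$ converge to independent Poisson variables with means $c^\ell/(2\ell)$.

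\medskip
\noindent{\bf Proof of Theorem \ref{coarse}.}\ An acyclic graph has a proper $2$-coloring, which is good. On the other hand, let $h=v(H_1)+v(H_2)$. With probability bounded away from zero, $G(n,c/n)$ contains $2h$ disjoint triangles. Any $2$-coloring leaves a monochromatic edge in each of them. Some color class then spans $h$ disjoint edges, so it contains both $H_1$ and $H_2$. \epf

\section{Forests}

From now on the tuple is not exceptional. Say that a monotone increasing graph property $\cA$ has a {\em wide window} if there is a constant $\alpha>0$ such that, along an infinite sequence of $n$, there are $p_1<p_2$ with
$$ p_1,p_2=\Theta(n^{-1/m}),\qquad \log(p_2/p_1)=\omega\big((\log n)^{-1/3}\big), $$
and $\alpha\le\Pr[G(n,p)\in\cA]\le1-\alpha$ for all $p\in[p_1,p_2]$. Limits are then taken along this sequence. By (\ref{order}), if Theorem \ref{main} fails then the Ramsey property has a wide window. The aim of this section is the following special case.

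\begin{proposition}\label{forests}
If all the $H_i$ are forests, then the Ramsey property does not have a wide window.
\end{proposition}

The first three lemmas below hold for every $m$ and will be used again in Section 4. We rely on Bourgain's theorem \cite[Appendix]{F99}, in the quantitative form given in \cite[Section 10.5]{OD}.

\begin{theorem}[Bourgain]\label{bourgain}
For every $\alpha>0$ there is $C\ge1$ with the following property. Let $\cA$ be increasing and let $f(p)=\Pr[G(n,p)\in\cA]$. Suppose that $\alpha\le f(p)\le1-\alpha$ and $pf'(p)\le K$, where $K\ge1$. Put $\tau=e^{-CK^2}$ and assume $CKp<\tau$. Call a fixed set $B$ of at most $CK$ edges a booster if $\Pr[G(n,p)+B\in\cA]\ge f(p)+\tau$. Then $G(n,p)$ contains a booster with probability at least $\tau$.
\end{theorem}

In \cite{OD} the variance is assumed to be at least $0.01$. Any fixed $\alpha$ reduces to that case by taking the AND or the OR of boundedly many independent copies of the event. The statement there also allows restrictions that lower the probability by $\tau$. These cannot occur here, since fixing $CK$ coordinates lowers the probability of an increasing event by at most $CKp$.

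Let $B=B(n)$ be a graph on $b\ge1$ vertices and let $\gamma=\gamma(n)>0$. We call $(B,\gamma)$ {\em admissible} if
$$ e(S)\le m|S|\ \mbox{ for all }S\subseteq V(B),\qquad \gamma\le1/\log n,\qquad \gamma^b=n^{-o(1)}. $$
In this case $b=o(\log n)$, and each of $(2b)^b$, $r^b$ and $\gamma^{-O(b)}$ is $n^{o(1)}$.

\begin{lemma}\label{booster}
Suppose that $\cA$ has a wide window. Then there are $p=\Theta(n^{-1/m})$, $\tau>0$ and a graph $B$ such that $(B,\gamma)$ is admissible for $\gamma=\tau^2$, and independent random graphs $Z=G(n,p)$ and $R=G(n,\gamma n^{-1/m})$ satisfy
\begin{align}
\Pr[Z\notin\cA,\ Z+\beta(B)\in\cA]&\ge\tau\quad\mbox{for every placement $\beta$ in $[n]$},\label{boost}\\
\Pr[Z\notin\cA,\ Z+R\in\cA]&=o(\tau).\label{flat}
\end{align}
\end{lemma}

\pf Choose $K$ with $\log\log n\le K=o((\log n)^{1/3})$ and $\log(p_2/p_1)\ge2/K$. Let $\tau=e^{-CK^2}$ be as in Theorem \ref{bourgain}, and put $\eta=\gamma n^{-1/m}/p_1=O(\tau^2)$. The function $g(x)=f(e^x)$ is increasing with values in $[0,1]$, so
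$$ \int_{\log p_1}^{\log p_2}\Big(g'(x)+\frac{g(x+\eta)-g(x)}{\eta}\Big)dx\le2. $$
Hence some $p\in[p_1,p_2]$ satisfies both $pf'(p)\le K$ and $f(e^\eta p)-f(p)\le K\eta=o(\tau)$. The edge probability of $Z+R$ is at most $e^\eta p$, which gives (\ref{flat}).

Since $m$ is rational, negative numbers of the form $v-j/m$ with integers $v,j$ are bounded away from zero. Thus the expected number of subgraphs of $Z$ with $j\le CK$ edges and $v<j/m$ vertices is at most $K^{O(K)}n^{-\Omega(1)}$. This is smaller than $\tau=n^{-o(1)}$. By Theorem \ref{bourgain}, there is therefore a booster $B$ with no such subgraph. It has $b\le2CK$ vertices, so $b\log(1/\gamma)=O(K^3)=o(\log n)$, and $(B,\gamma)$ is admissible. By symmetry every copy of $B$ is a booster, which gives (\ref{boost}). \epf

We will show that (\ref{boost}) and (\ref{flat}) are incompatible. Subgraphs of $R$ will be found by the following routine form of Janson's inequality.

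\begin{lemma}\label{janson}
Let $F$ be a graph on $k$ vertices, and let $\cG$ be a family of at least $\rho y^k>0$ placements of $F$ in a set $Y\subseteq[n]$ of size $y$. Let $\Phi$ be the minimum of $y^{v(J)}q^{e(J)}$ over subgraphs $J\subseteq F$ with at least one edge. Then
$$ \Pr[\mbox{no $\beta\in\cG$ has }\beta(F)\subseteq G(n,q)]\le\exp\Big(-\frac{\rho\Phi}{2(2k)^k}\Big). $$
If $F$ has no edges, the probability is zero.
\end{lemma}

\pf The expected number of placements that appear is $\lambda\ge\rho y^kq^{e(F)}$. Let $\Delta$ be the expected number of ordered pairs $\beta,\beta'\in\cG$, possibly equal, that both appear and share an edge. Given $\beta$, classify $\beta'$ by the set $S$ of vertices that it sends into the image of $\beta$. This set spans an edge of $F$. Each $S$ allows at most $k^ky^{k-|S|}$ choices of $\beta'$, and these share at most $e(S)$ edges with $\beta$. So $\Delta\le\lambda(2k)^ky^kq^{e(F)}/\Phi$. Janson's inequality \cite[Theorem 2.14]{JLR} bounds the probability by $\exp(-\lambda^2/(2\Delta))$. \epf

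We now build the tree. Let $\cF\subseteq[n]^s$ consist of at least $\gamma n^s$ sequences, where $0\le s\le1/\gamma$. For $u\in[n]^j$ with $j\le s$, let $d(u)$ be the fraction of the $n^{s-j}$ continuations of $u$ that lie in $\cF$. Following \cite{SV}, call $u$ {\em active} if
$$ d(u)\ge\gamma-j\gamma^2/2. $$
The empty sequence is active. Every active sequence has $d(u)\ge\gamma/2$, so active sequences of length $s$ belong to $\cF$. If $u$ is active and $j<s$, let $A(u)$ be the set of $x$ for which $(u,x)$ is active. As $d(u)$ is the average of $d(u,x)$ over $x$, we have $d(u)\le|A(u)|/n+\gamma-(j+1)\gamma^2/2$. Therefore
\begin{equation}\label{children}
|A(u)|\ge\gamma^2n/2.
\end{equation}

\begin{lemma}\label{tree}
Fix $0<\theta\le1$ and a graph $T$ with $h$ vertices and at least one edge, such that $v(J)-e(J)/m\ge\theta$ for every $J\subseteq T$ with an edge. Let $n^{-o(1)}\le\gamma\le1/\log n$, let $\cF$ be as above, and let $q\ge\gamma n^{-1/m}/2$. Then a.s.\ there is a set $Y$ of $y=h\gamma^{e(T)+3}n^\theta$ vertices, partitioned into blocks of size $h$, such that
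\begin{enumerate}
\item every block spans a copy of $T$ in $G(n,q)$;
\item for every active $u$ of length less than $s$, the set $A(u)$ contains at least $\gamma^{3h}y$ blocks.
\end{enumerate}
The failure probability tends to zero uniformly in $\cF$.
\end{lemma}

\pf Fix a set of at most $y$ vertices. By Lemma \ref{janson}, the probability that no copy of $T$ avoids it is $\exp(-\Omega(\gamma^{e(T)}n^\theta))$. There are $\exp(O(y\log n))=\exp(O(\gamma^{e(T)+2}n^\theta))$ such sets. So a.s.\ we can greedily find $y/h$ disjoint copies of $T$.

Condition on the existence of that many disjoint copies, and choose an ordered family of them uniformly at random. Their vertex sets are the blocks. By symmetry, they form a uniformly random sequence of disjoint $h$-sets. Fix an active $u$ and reveal the vertices of the blocks one at a time. By (\ref{children}) and $y\le\gamma^2n/4$, each falls in $A(u)$ with conditional probability at least $\gamma^2/4$. The number of blocks inside $A(u)$ thus dominates a binomial variable with mean $(\gamma^2/4)^hy/h\ge2\gamma^{3h}y$. By Chernoff's bound it is less than $\gamma^{3h}y$ with probability at most $\exp(-n^{\theta-o(1)})$. There are at most $n^s=\exp(n^{o(1)})$ choices of $u$. \epf

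For the rest of this section all the $H_i$ are forests, so $m=1$. Let $T=H_1\sqcup\dots\sqcup H_r$ and $h=v(T)$. No copy of $T$ is monochromatic in a good coloring.

Every pseudoforest has a proper $3$-coloring. It also has a $2$-coloring whose monochromatic edges form a matching in a prescribed color: delete an edge from each odd cycle and color the rest properly, giving the ends of the deleted edges that color. Since the tuple is not exceptional, it follows that no pseudoforest is Ramsey.

It is convenient to pass to a property that is unaffected by adding a disjoint pseudoforest. Let $\cA^*$ be the class of graphs $G$ such that $G\sqcup P$ is Ramsey for some pseudoforest $P$. This class is closed under taking supergraphs and contains all Ramsey graphs.

\begin{lemma}\label{close}
Uniformly in $p$, the probability that $G(n,p)$ lies in $\cA^*$ but is not Ramsey tends to zero.
\end{lemma}

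\pf Put $t=(r+4)h$. We claim that if $G$ contains $t$ disjoint copies of $T$, and also $t$ disjoint odd cycles, then every good coloring of $G$ extends to a good coloring of $G\sqcup P$ for every pseudoforest $P$.

Call a color class {\em large} if it has at least $h$ vertices. Adding isolated vertices to a large class creates no forbidden copy, since unused old vertices could replace them. So if three classes are large, we color $P$ properly with their colors. Suppose that at most two are large. The other classes contain fewer than $rh$ vertices in all, so some copy of $T$ avoids them. Hence exactly two classes are large. At least $4h$ of the odd cycles lie in their union, and so one of the two spans a matching with $2h$ edges. Adding isolated vertices and isolated edges to this class creates no forbidden copy, because the new components of such a copy could be moved to unused edges of the matching. We color $P$ with the two colors so that its monochromatic edges form a matching in this class. The claim follows.

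Now fix $0<c<1$. For $p\le c/n$, the graph $G(n,p)$ is a.s.\ a pseudoforest and so is not in $\cA^*$. For $p\ge c/n$, it fails the hypothesis of the claim with probability at most $\Pr[X_c<t]+o(1)$, where $X_c$ is Poisson with mean $\sum_{\ell\ge3\ \mathrm{odd}}c^\ell/(2\ell)$. This mean tends to infinity as $c\to1$. \epf

\noindent{\bf Proof of Proposition \ref{forests}.}\ Suppose that the Ramsey property has a wide window. By Lemma \ref{close}, so does $\cA^*$. Apply Lemma \ref{booster} to $\cA^*$. The resulting graph $B$ is a pseudoforest, and we place it on a fixed set $W$ of $b$ vertices. As in \cite{AF}, we shift attention from $W$ to its neighbors.

Let $V'=[n]\setminus W$ and $Z'=Z[V']$. Reveal $Z'$, $Z[W]$, and the number of neighbors in $V'$ of each vertex of $W$. Call this information {\em typical} if $Z[W]$ is empty and the number $s$ of edges leaving $W$ is at most $\log n$. Since $b=o(\log n)$ and $p=\Theta(1/n)$, it is atypical with probability at most $n^{-1+o(1)}=o(\tau)$.

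Given typical information, list the vertices of $W$ as $x_1,\dots,x_s$, each repeated as many times as its degree in $Z$. For $u\in(V')^s$ define
$$ Z_u=Z'+B+\{x_1u_1,\dots,x_su_s\},\qquad\mbox{and let}\qquad \cF=\{u:\ Z_u\in\cA^*\}. $$
Conditionally, $Z+B$ is distributed as $Z_u$, where $u$ is uniform among the sequences that give $s$ distinct edges. These make up a $1-o(1)$ fraction of $(V')^s$. Call the information {\em rich} if it is typical and $|\cF|\ge\gamma|V'|^s$. If it is typical but not rich, then $Z+B\in\cA^*$ with conditional probability at most $2\gamma$. So (\ref{boost}) gives
$$ \Pr[Z\notin\cA^*\mbox{ and the information is rich}]\ge\tau-2\gamma-o(\tau)\ge\tau/2. $$
To contradict (\ref{flat}), it suffices to show that for rich information the graph $G'=Z'+R[V']$ is a.s.\ in $\cA^*$.

Apply Lemma \ref{tree} on the vertex set $V'$ to $\cF$ and $R[V']$, with $\theta=1$, and assume its conclusion. For each $u\in\cF$ choose a pseudoforest witnessing that $Z_u\in\cA^*$, and let $P$ be the disjoint union of all of them. If $G'\notin\cA^*$, then $G'\sqcup B\sqcup P$ has a good coloring $\chi$. No block is monochromatic under $\chi$. Starting from the empty sequence, we can therefore choose $u_1,\dots,u_s$ in turn, taking $u_j$ from a block inside $A(u_1,\dots,u_{j-1})$ so that $\chi(u_j)\ne\chi(x_j)$. The resulting sequence $u$ is active, so $u\in\cF$. But no edge $x_ju_j$ is monochromatic, so $\chi$ is a good coloring of $Z_u\sqcup P$. This contradicts the choice of $P$. \epf

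\section{General graphs}

Suppose now that some $H_i$ contains a cycle, so that $m>1$. Degrees in $Z$ are then polynomially large, and the tree can no longer control the colors of all the neighbors of $B$. We prove instead the following statement about randomly perturbed graphs, in which $Z$ is arbitrary.

\begin{proposition}\label{perturbed}
Let $m>1$ and let $(B,\gamma)$ be admissible. Let $Z$ be any graph on $[n]$ such that $Z+\beta(B)$ is Ramsey for at least $\gamma n^b$ placements $\beta$. Then for $R=G(n,\gamma n^{-1/m})$, the graph $Z+R$ is Ramsey with probability $1-o(1)$, uniformly in $Z$.
\end{proposition}

Let $\cF$ be the family of these placements. We may assume that $R$ contains two independent copies $R_1,R_2$ of $G(n,q)$, where $q=\gamma n^{-1/m}/2$. The first provides the blocks of Lemma \ref{tree}. Using the second, we will show that a.s.
\begin{quote}
$(*)$\quad for every good coloring $\chi$ of $R$ there is $\beta\in\cF$ such that every edge of $\beta(B)$ that is monochromatic under $\chi$ belongs to $R$.
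\end{quote}
This implies the proposition. Indeed, a good coloring of $Z+R$ would be good for $R$, and hence also for $Z+\beta(B)$, which is Ramsey.

We use one estimate repeatedly. Every $J\subseteq B$ has at most $b$ vertices and at most $mb$ edges. So by admissibility, with $y$ as in Lemma \ref{tree},
\begin{equation}\label{count}
y^{v(J)}q^{e(J)}\ge n^{\theta v(J)-e(J)/m-o(1)},\qquad n^{v(J)}q^{e(J)}\ge n^{v(J)-e(J)/m-o(1)},
\end{equation}
uniformly in $J$. We begin with the case that includes all symmetric tuples.

\begin{lemma}\label{equal}
If $m=a>1$, then $(*)$ holds almost surely.
\end{lemma}

\pf Every subgraph of $B$ has average degree at most $2m$. We can therefore order $V(B)$ so that each vertex has at most $2m$ earlier neighbors. The graph $T=H_1\sqcup\dots\sqcup H_r$ has $m_1(T)=m$, so Lemma \ref{tree} applies to $T$, $\cF$ and $R_1$ with $\theta=1$. Fix $R_1$ and the resulting set $Y$.

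Let $\psi$ be an $r$-coloring of $Y$ with no monochromatic block. We place the vertices of $B$ in order. Given the current active sequence $u$, choose any of the at least $\gamma^{3h}y$ blocks inside $A(u)$. It contains two different colors, and one of them occurs on at most $m$ of the earlier neighbors of the next vertex of $B$. Place that vertex at a point of the block that has this color. As the blocks are disjoint, we obtain at least $(\gamma^{3h}y)^b$ different members of $\cF$.

At least an $r^{-b}$ fraction of them induce the same coloring of $V(B)$. Call this family $\cG_\psi$, so that $|\cG_\psi|\ge n^{-o(1)}y^b$. Let $F_\psi$ be the spanning subgraph of $B$ formed by the monochromatic edges of that coloring. In $F_\psi$ each vertex has at most $m$ earlier neighbors. The first two vertices of a subgraph span at most one edge, so every $J\subseteq F_\psi$ with an edge satisfies
$$ e(J)\le1+m(v(J)-2),\qquad\mbox{that is,}\qquad v(J)-e(J)/m\ge2-1/m. $$
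By (\ref{count}) and Lemma \ref{janson}, the probability that no $\beta\in\cG_\psi$ has $\beta(F_\psi)\subseteq R_2$ is at most $\exp(-n^{2-1/m-o(1)})$. There are at most $r^n$ colorings $\psi$, and $2-1/m>1$. So a.s.\ every $\psi$ has such a placement. A good coloring of $R$ has no monochromatic block, so its restriction to $Y$ is one of these colorings. \epf

When $m>a$, almost all vertices must receive color $1$, and the two kinds of vertices have to be found on different scales. We prepare for this by splitting $B$ into two parts. The next lemma is a density version of the fact, contained in Kreuter's theorem, that $B$ is not Ramsey.

\begin{lemma}\label{split}
Let $m>a\ge1$, and let $B$ be a graph with $e(S)\le m|S|$ for all $S\subseteq V(B)$. Then $V(B)$ has a partition into sets $V_1,V_2$, possibly empty, such that
\begin{enumerate}
\item $e(S)<m|S|-a$ for every non-empty $S\subseteq V_1$;
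\item $e(S)<a(|S|-1)$ for every $S\subseteq V_2$ with $|S|\ge2$.
\end{enumerate}
\end{lemma}

\pf Say that a set has {\em type 1} if it is inclusion-minimal among non-empty sets with $e(S)\ge m|S|-a$. Such a set has at least three vertices, since $m-a>0$ and $2m-a>1$. Say that a set has {\em type 2} if it is inclusion-minimal among sets with $|S|\ge2$ and $e(S)\ge a(|S|-1)$. Deleting a vertex from such a set leaves at most $a(|S|-2)$ edges, so each of its vertices has at least $a$ neighbors in it.

Suppose that the lemma fails. Then there are families $\cS_1,\cS_2$ of sets of types 1 and 2 such that every partition has, for some $i$, a member of $\cS_i$ inside $V_i$. Choose them with $|\cS_1|+|\cS_2|$ as small as possible. Let $x\in S\in\cS_i$. By minimality there is a partition whose only violation is $S\subseteq V_i$. Moving $x$ to the other part must create a violation, and this is a member of $\cS_{3-i}$ that meets $S$ exactly in $x$. It follows that the two families have the same non-empty union $U$, and that
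\begin{equation}\label{outside}
\mbox{if $x\in S\in\cS_1$, then $x$ has at least $a$ neighbors in $U\setminus S$.}
\end{equation}

Let $D$ be the vertex set of a connected component of the hypergraph $\cS_1$. Choose a smallest connected subfamily $S_1,\dots,S_t$ that covers $D$, ordered so that each set after the first meets an earlier one. Do this for every component, and call an edge of $B$ {\em inner} if it lies within a chosen set. The set $S_1$ spans at least $m|S_1|-a$ edges. For $j\ge2$ put $I=S_j\cap(S_1\cup\dots\cup S_{j-1})$. If $I\ne S_j$, then $e(I)<m|I|-a$ because $S_j$ has type 1, so $S_j$ brings more than $m|S_j\setminus I|$ new edges. This happens for $j=2$, since no set of type 1 contains another. Hence $D$ spans at least $m|D|-a$ inner edges, and strictly more if $t\ge2$.

Call a vertex {\em private} if it lies in exactly one chosen set. By (\ref{outside}), a private vertex is incident with at least $a$ edges of $B[U]$ that are not inner. If $t=1$, then $D$ has at least three private vertices. If $t\ge2$, then the intersection graph of $S_1,\dots,S_t$ has two nodes that are not cut nodes. By the minimality of $t$, each of these two sets contains a private vertex.

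Charge each inner edge to its component, and charge half of every other edge of $B[U]$ to the component of each of its ends. In both cases $D$ receives more than $m|D|$. Summing over the components gives $e(U)>m|U|$, a contradiction. \epf

\begin{lemma}\label{unequal}
If $m>a$, then $(*)$ holds almost surely.
\end{lemma}

\pf Put $\theta=a/m<1$. Let $N$ be a common denominator of the rationals $\theta$ and $1/m$, and put $\zeta=1/(2N)$. Then $\theta+2\zeta\le1$. Take the partition of Lemma \ref{split}. Dividing its strict inequalities by $m$, we see that every subgraph $J$ with an edge satisfies
\begin{align}
v(J)-e(J)/m&\ge\theta+2\zeta\qquad\mbox{if }J\subseteq B[V_1],\label{one}\\
\theta v(J)-e(J)/m&\ge\theta+2\zeta\qquad\mbox{if }J\subseteq B[V_2].\label{two}
\end{align}
Order $V(B)$ with $V_2$ first. By the definition of $m$, Lemma \ref{tree} applies to $T=H_1$, $\cF$ and $R_1$ with this $\theta$. Fix $R_1$ and the resulting set $Y$, and note that $y\le n^\theta$. We claim that $R_2$ a.s.\ has the following three properties.

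\begin{enumerate}
\item[(i)] For every $r$-coloring of $Y$ in which no block has color $1$ throughout, there is an active sequence $u\in Y^{|V_2|}$ that avoids color $1$ and maps the edges of $B[V_2]$ into $R_2$.
\item[(ii)] For every active $u$ of length $|V_2|$ and every set $X$ of at most $n^{\theta+\zeta}$ vertices, some continuation of $u$ in $\cF$ maps $V_1$ outside $X$ and maps the edges of $B[V_1]$ into $R_2$.
\item[(iii)] Every set of $z=n^{\theta+\zeta}/r$ vertices spans in $R_2$ a copy of each of $H_2,\dots,H_r$.
\end{enumerate}

For (i), fix the coloring and descend $|V_2|$ levels of the tree, always taking a vertex whose color is not $1$. This gives at least $(\gamma^{3h}y)^{|V_2|}\ge n^{-o(1)}y^{|V_2|}$ active sequences. They are placements of $B[V_2]$, because they extend to members of $\cF$. By (\ref{count}), (\ref{two}) and Lemma \ref{janson}, all of them fail with probability at most $\exp(-n^{\theta+2\zeta-o(1)})$. There are only $r^y$ colorings.

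For (ii), fix $u$ and $X$. At least a $\gamma/2$ fraction of the continuations of $u$ lie in $\cF$, and at most a $bn^{-\zeta}=o(\gamma)$ fraction map a vertex of $V_1$ into $X$. By (\ref{count}), (\ref{one}) and Lemma \ref{janson}, the failure probability is again at most $\exp(-n^{\theta+2\zeta-o(1)})$. The number of pairs $(u,X)$ is at most $\exp(n^{\theta+\zeta+o(1)})$.

For (iii), let $J\subseteq H_i$ have an edge, where $i\ge2$. Then $e(J)/m\le\theta(v(J)-1)$, so $z^{v(J)}q^{e(J)}\ge zn^{\zeta-o(1)}$. By Lemma \ref{janson}, a fixed $z$-set fails with probability at most $\exp(-zn^{\zeta-o(1)})$. There are at most $n^z$ such sets. This proves the claim.

Now let $\chi$ be a good coloring of $R$, and let $X$ be the set of vertices whose color is not $1$. By (iii), $|X|\le n^{\theta+\zeta}$. Every block spans a copy of $H_1$ and therefore meets $X$. So (i) gives an active sequence $u$ inside $X$, and (ii) continues it to a placement $\beta\in\cF$ that maps $V_1$ outside $X$. No edge between $\beta(V_1)$ and $\beta(V_2)$ is monochromatic, and all other edges of $\beta(B)$ lie in $R_2$. \epf

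Lemmas \ref{equal} and \ref{unequal} together prove Proposition \ref{perturbed}.

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}\ By Proposition \ref{forests} we may assume $m>1$. Suppose that the Ramsey property has a wide window, and apply Lemma \ref{booster}. Average (\ref{boost}) over all placements. With probability at least $\tau/2$, the graph $Z$ is not Ramsey but $Z+\beta(B)$ is Ramsey for at least a $\tau/2$ fraction of them. There are $(1-o(1))n^b$ placements and $\gamma=o(\tau)$, so Proposition \ref{perturbed} applies to every such $Z$. Consequently
$$ \Pr[Z\mbox{ is not Ramsey and }Z+R\mbox{ is Ramsey}]\ge(1-o(1))\,\tau/2, $$
which contradicts (\ref{flat}). \epf

\end{document}
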